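\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\ga}{\mathfrak a}
\newcommand{\g}{\mathfrak g}
\newcommand{\gl}{\mathfrak l}
\newcommand{\qq}{\mathfrak q}
\newcommand{\FF}{\mathfrak F}
\newcommand{\NN}{\mathrm N}
\newcommand{\bK}{\mathbf K}
\newcommand{\cT}{\mathcal T}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cIS}{c_{\mathrm{IS}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
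\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\d}{\,\mathrm{d}}
\numberwithin{equation}{section}

\title{Conductor zeta function for the $\GL(n)$ universal family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For conductors holomorphic in a wide enough tube, we continue the conductor zeta function of the universal family of $\GL_n$, over any number field, to $\Re s>n$. This gives a Weyl law with error $O(X^{n+\eps})$ once the counting function is averaged over a shrinking window. For $\GL_2$ over $\Q$ we find the lower order terms and show that a remainder $O(X^{1/2+\eps})$ is equivalent to the Riemann hypothesis. We also give counterexamples to the power savings stated earlier for the unaveraged count.
\end{abstract}

\maketitle

\section{Introduction}

The universal family of $\GL_n$ over a number field $F$ is the set $\FF_n$ of unitary cuspidal automorphic representations with central character trivial on the diagonal copy of $\R_+$. It is ordered by the analytic conductor $c(\pi)$ of Iwaniec and Sarnak \cite{IS}. Put
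\[
N(X)=|\{\pi\in\FF_n: c(\pi)\leq X\}|,\qquad Z(s)=\sum_{\pi\in\FF_n}c(\pi)^{-s}.
\]
Brumley and Mili\'cevi\'c \cite{BM} conjectured that $N(X)\sim\mathscr C X^{n+1}$. They proved it, saving a factor $\log X$, for $n\leq2$, and for $n\geq3$ when $\pi_\infty$ is required to be spherical.

Brumley, Lesesvre and Mili\'cevi\'c \cite{BLM} then studied the conductor zeta function $Z(s)$, for variants of the conductor which are holomorphic in the spectral parameter. They continue it to $\Re s>n$ when $n=1$, and when $n=2$ and $F=\Q$. Their Theorem~1.1 states the error terms $X^{2-2/(r+2)+\eps}$ and $X^{7/3+\eps}$ for $N(X)$ in these two cases, $r$ being the unit rank. We treat every $n$ and $F$, and reach the exponent $n$.

One difference between the two statements must be made clear first. Passing from $Z(s)$ to a power saving for $N(X)$ requires polynomial growth in vertical strips, and \cite{BLM} does not establish it. The contour shifts in their Lemma~2.2 and \S6.4 evaluate $c(\nu)^{-s}$ at non-real $\nu$, where it is exponentially large in $\Im s$. Theorem~\ref{thm3} shows that both halves of their theorem fail as stated. We therefore work mainly with the local average
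\[
N^\Delta(X)=\frac1{\sqrt{2\pi}}\int_\R N(Xe^{\Delta y})\,e^{-(n+1)\Delta y}e^{-y^2/2}\d y,
\]
whose relative width $\Delta$ may tend to zero.

\subsection{Main results}
A \emph{conductor of width $A$} is a function comparable to that of Iwaniec--Sarnak and holomorphic in a tube of radius $A$; see Definition~\ref{def}. There are explicit examples of every width, and Booker's axiomatic conductor \cite{Bo} has width $1/2$. Let $\theta_n=\frac12-\frac1{n^2+1}$ and
\[
\mathscr C=\frac{\vol[\GL_n]}{n+1}\,\frac{\zeta_F^*(1)}{\zeta_F(n+1)^{n+1}}\int c(\pi_\infty)^{-n-1}\d m^{\rm pl}_\infty(\pi_\infty).
\]

\begin{theorem}\label{thm1}
For every $n\geq1$ and every number field $F$ there is $A_0>1$ with the following property. Let $c$ be a conductor of width $A>\theta_n$, and put $\eta=\min\{1,(A-\theta_n)/(A_0-\theta_n)\}$.
\begin{enumerate}
\item $Z(s)$ continues meromorphically to $\Re s>n+1-\eta$. Its only pole there is at $s=n+1$, and is simple with residue $(n+1)\mathscr C$.
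\item For each $\eps>0$ there is $\kappa>0$ such that, for $X\geq1$ and $0<\Delta\leq1$,
\[
N^\Delta(X)=\mathscr CX^{n+1}+O_\eps\big(X^{n+1-\eta+\eps}e^{\kappa/\Delta^2}\big).
\]
\item For each $\eps>0$ there is $K$ such that, for large $X$, some $X'\in[X,KX]$ satisfies $|N(X')-\mathscr CX'^{\,n+1}|\leq X'^{\,n+1-\eta+\eps}$.
\end{enumerate}
In particular, if $A\geq A_0$ and $(\log X)^{-1/3}\leq\Delta\leq 1$, then
\[
N^\Delta(X)=\mathscr CX^{n+1}+O_\eps(X^{n+\eps}).
\]
\end{theorem}

Thus the axiomatic conductor, which \cite{BLM} had to exclude for $n=2$, admits a power saving in every rank. For $\GL_2$ over $\Q$ we can go much further. The case $a=1$ below is the model conductor of \cite{BLM}.

\begin{theorem}\label{thm2}
Let $n=2$, $F=\Q$, $a\geq1$, and fix $\Delta>0$. Give the principal series of parameter $\nu$ the conductor $a^2+\nu^2$, and the discrete series of weight $k$ the conductor $k^2$. There are $b>0$ and a quadratic polynomial $P$, with leading coefficient $-3e^{\Delta^2/2}/(16a^3\zeta(2)^4)$, such that
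\[
N^\Delta(X)=\mathscr CX^3+X^2P(\log X)-\frac{9e^{2\Delta^2}}{2\pi^4a^2}X+O\big(X^{1-b/\log\log X}\big).
\]
The remainder is $O_\eps(X^{1/2+\eps})$ for all $\eps>0$ if and only if the Riemann hypothesis holds.
\end{theorem}

This conductor is the restriction of one of width $a$. So the exponent $n$ in Theorem~\ref{thm1} cannot be lowered for $n=2$, $F=\Q$. It also follows that $N(X)-\mathscr CX^3=\Omega_-(X^2\log^2X)$.

\begin{theorem}\label{thm3}
\begin{enumerate}
\item For $n=1$, $F=\Q(i)$ and the axiomatic conductor, $N(X)-\mathscr CX^2$ is not $O(X^\theta)$ for any $\theta<5/4$.
\item For $n=2$ and $F=\Q$, there is a conductor satisfying \cite[Definition~4.1]{BLM} for which $N(X)-\mathscr CX^3$ is not $O(X^\theta)$ for any $\theta<3$.
\end{enumerate}
\end{theorem}

By (1), the averaging in Theorem~\ref{thm1} cannot be dropped in general. Part (2) exploits the absence of a growth condition off the real axis in \cite{BLM}. It says nothing about $c(\nu)=1+\nu^2$. For that conductor we neither prove nor disprove a power saving for $N(X)$ at all $X$.

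\subsection{Comments on the proof}
As in \cite{BM} we sieve for newforms and apply Arthur's trace formula, and as in \cite{BLM} we sum over the levels before estimating the geometric side. The non-compactness of the quotient is handled by the methods of Finis, Lapid and M\"uller \cite{FL16,FLM11,FLM15}. For a fixed archimedean test function this would be enough.

The main difficulty is that $c(\pi_\infty)^{-s}$ is supported on the whole archimedean dual and decays slowly. To reach $\Re s>n$ we need an estimate with the right power of $c(\pi_\infty)$, whereas the invariant Paley--Wiener theorem provides test functions with no bounds. This lack of bounds is what confined \cite{BM} to the spherical spectrum.

We never bound these test functions. The remainder in the trace formula is an invariant distribution, which we show to be nearly bounded as a local convolution operator on $L^2$. We then regard $\GL_n$ as an open subset of its Lie algebra and take the additive Fourier transform. The convolution bound controls this transform on certain boxes, which are multi-scale relatives of the analytic newvectors of Jana and Nelson \cite{JN}. Invariance and Bouaziz's theorem \cite{Bou} turn this into a bound involving only the traces of the test function. We have not computed $A_0$.

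\subsection{Structure of the paper}
Section~\ref{sec:prelim} fixes notation. Sections~\ref{sec:global} and~\ref{sec:local} contain the global and archimedean estimates. The three theorems are proved in Sections~\ref{sec:zeta}, \ref{sec:GL2} and~\ref{sec:sharp}. The appendices state the results we quote on the trace formula and on real groups.

\section{$\GL_n$ preliminaries}\label{sec:prelim}

Implied constants may depend on $n$, $F$, the conductor and $\eps$. The letter $C$ denotes a constant, not always the same, \emph{depending only on $n$ and $F$}.

\subsection{Groups and measures}
Let $G=\GL_n$, $G_\infty=G(F\otimes\R)=A_G\times G^1_\infty$ and $[G]=G(F)\backslash G(\A)^1$. Let $\bK=\bK_\infty\bK_f$ be the standard maximal compact subgroup, with $\vol\bK_f=1$. Write $m^{\rm pl}_\infty$ for the Plancherel measure of $G_\infty^1$. For $B\geq2$, let $G_\infty(B)$ be the set of $g$ such that all $g_v^{\pm1}$ have operator norm at most $B$.

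Let $K_1(\qq)\subset\bK_f$ be the stabilizer of the row vector $(0,\dots,0,1)$ modulo $\qq$. Let $\varphi_n(\qq)$ be its index and $e_\qq$ its idempotent. For $\pi$ of arithmetic conductor $\qq_\pi$, newform theory \cite{JPSS,Re} gives the second of the identities
\begin{equation}\label{eq:new}
\sum_\qq\frac{\varphi_n(\qq)}{\NN\qq^s}=\frac{\zeta_F(s-n)}{\zeta_F(s)},\qquad
\sum_\qq\frac{\dim\pi_f^{K_1(\qq)}}{\NN\qq^s}=\frac{\zeta_F(s)^n}{\NN\qq_\pi^s}.
\end{equation}

\subsection{Archimedean spectrum}
A \emph{datum} $\delta$ assigns to each $v\mid\infty$ a list of blocks of total size $n$. At a real place a block is $\sgn^k$ with $k\in\{0,1\}$, or the discrete series $D_k$ of $\GL_2(\R)$ with $k\geq2$. At a complex place it is $(z/|z|)^k$ with $k\in\Z$. Twisting the $j$-th block by $|\det|_v^{i\nu_j}$ and inducing gives a representation $\pi_{\delta,\nu}$ of $G_\infty$. Put
\[
\cIS(\delta,\nu)=\prod_j(1+|k_j|+|\nu_j|)^{m_j},
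\]
where $m_j=1$ for the blocks $\sgn^k$ and $m_j=2$ otherwise.

A \emph{spectral function} is a function of $(\delta,\nu)$ invariant under reordering the blocks at each place. An example is $h_f(\delta,\nu)=\tr\pi_{\delta,\nu}(f)$, for $f\in C_c^\infty(G_\infty)$. The norm $\|h\|_2$ refers to the measure $\sum_\delta\int\mathrm d\nu$ on real $\nu$. The set $\{\cIS\leq Y\}$ has measure $\ll Y^{1+\eps}$, and the Plancherel density is $\ll\cIS^{n-1}$. Hence $\int\cIS^{-\sigma}\d m^{\rm pl}_\infty$ converges for $\sigma>n$.

If $\pi\in\FF_n$, then $\pi_\infty\simeq\pi_{\delta,\nu}$ with $|\Im\nu_j|\leq\theta_n$ \cite{LRS,MS}. Since $\pi$ is unitary, $(\delta,\bar\nu)$ is a reordering of $(\delta,\nu)$.

\subsection{Archimedean conductor}
The \emph{tube of width $A$} is the set where all $|\Im\nu_j|<A$.

\begin{definition}\label{def}
A \emph{conductor of width $A$} is a function $c=e^\ell$, where $\ell$ is a spectral function, holomorphic in the tube of width $A$ and real for real $\nu$, such that $\ell-\log\cIS$ is bounded on each narrower tube, uniformly in $\delta$.
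\end{definition}

For $A>\theta_n$ and $\pi\in\FF_n$ we put $c(\pi)=\NN\qq_\pi\, c(\pi_\infty)$, which is positive by Schwarz reflection. The function
\[
c_a(\delta,\nu)=\prod_j(a^2+k_j^2+\nu_j^2)^{m_j/2}
\]
has width $a$. By Stirling's formula the axiomatic conductor $\exp\big(\frac{L'}L(\frac12,\pi_\infty)+\frac{L'}L(\frac12,\tilde\pi_\infty)\big)$ has width $1/2$.

\section{The trace formula on average over the level}\label{sec:global}

For $f\in C_c^\infty(G^1_\infty)$ define the invariant distribution
\[
E_\qq(f)=\sum_{\pi\in\FF_n}\dim\pi_f^{K_1(\qq)}\tr\pi_\infty(f)-\vol[G]\,\varphi_n(\qq)f(1).
\]
Let $B,Q,\Lambda\geq2$. In this section $\NN\qq\leq Q$, and $\phi,\phi_1,\phi_2\in C_c^\infty(G_\infty^1)$ are supported in $G_\infty(B)$. We write $x\preccurlyeq y$ for $|x|\ll_\eps B^C(Q\Lambda)^\eps y$, and
\[
\|\phi\|_\Lambda^2=\|\phi\|_{L^2}^2+\Lambda^{-1}\|\phi\|_{H^l}^2 .
\]
The Sobolev order $l$ is large in terms of $n$ and $F$. On $G_\infty(B)$ the left-invariant, right-invariant and Euclidean Sobolev norms agree up to factors $B^C$.

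\begin{prop}\label{prop:global}
We have
\begin{gather}
\sum_{\NN\qq\leq Q}|E_\qq(\phi_1*\phi_2)|\preccurlyeq Q^n\|\phi_1\|_\Lambda\|\phi_2\|_\Lambda,\label{eq:global}\\
\|R_{\rm disc}(\phi\otimes e_\qq)\|_\HS^2\preccurlyeq\NN\qq^n\|\phi\|_\Lambda^2.\label{eq:HS}
\end{gather}
\end{prop}

We argue by induction, assuming \eqref{eq:HS} for $\GL_m$ with $m<n$. Normalize $\|\phi_i\|_\Lambda=1$ and put $f=\phi_1*\phi_2$. Then $|f|\leq1$, and the derivatives of $f$ of order at most $l$ are $\ll B^C\Lambda$. The notation for the trace formula is in Appendix~\ref{app:TF}.

\subsection{Geometric contribution}
\begin{lemma}\label{lem:geom}
We have $\sum_{\NN\qq\leq Q}|J(f\otimes e_\qq)-\vol[G]\varphi_n(\qq)f(1)|\preccurlyeq Q^n$.
\end{lemma}

\begin{proof}
Let $|a_\qq|\leq1$. The sum $\sum a_\qq\big(J^t(f\otimes e_\qq)-\vol[G]\varphi_n(\qq)f(1)\big)$ is a polynomial in $t$ of degree less than $n$. Its value at $0$ is therefore $\ll$ its maximum on $[L,2L]$, for any $L>0$. Take $L=C\log(BQ\Lambda)$ with $C$ large. By (A1), up to a total error $O(1)$ we may replace $J^t$ by the integral of the kernel over $[G]_t$, and $\vol[G]$ by $\vol[G]_t$. Then only the terms $\gamma\neq1$ remain.

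Since $[G]_t$ is right $\bK$-invariant, we may average $e_\qq$ under conjugation by $\bK_f$. The value of the average at $k\in\bK_f$ is the number of primitive vectors modulo $\qq$ fixed by $k$. Let $\mathfrak m$ be the ideal generated by the entries of $k-1$. By the Smith normal form this number is at most $\NN\qq^{n-1}\NN(\qq+\mathfrak m)$. Its sum over $\NN\qq\leq Q$ is $\ll Q^n\tau(\mathfrak m)$, where $\tau$ counts divisors.

By reduction theory, each point of $[G]_t$ has a representative $x=ay$, with $y$ in a fixed compact set and $a=\mathrm{diag}(a_1,\dots,a_n)$ positive real, $1\ll a_i/a_{i+1}\ll e^{Ct}$. The measure in $a$ is $\ll\varrho(a)^{-1}\mathrm da$, where $\varrho(a)=\prod_{i<j}(a_i/a_j)^{[F:\Q]}$. Suppose that $x^{-1}\gamma x\in G_\infty(B^2)\bK_f$. Then $\gamma_{ij}$ lies in a fixed fractional ideal and its conjugates are $\ll B^2a_i/a_j$. So there are $\ll B^C\varrho(a)$ such $\gamma$.

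The ideal $\mathfrak m$ attached to $k=y_f^{-1}\gamma y_f$ contains a fixed nonzero multiple of each entry of $\gamma-1$. For $\gamma\neq1$ it thus has norm $\ll(Be^t)^C$, so that $\tau(\mathfrak m)\preccurlyeq1$. The integral over $a$ contributes $O(t^{n-1})$, and the lemma follows.
\end{proof}

\subsection{Eisenstein contribution}
\begin{lemma}\label{lem:ind}
Let $P=MN_P\neq G$. For $\lambda_0$ in a bounded subset of $\ga_M^*$,
\[
\int_{\lambda_0+i\ga_M^*}\|I_P(\lambda,\phi\otimes e_\qq)\|_\HS^2\d\lambda\preccurlyeq\NN\qq^{n-1}\|\phi\|_\Lambda^2.
\]
\end{lemma}

\begin{proof}
Let $M=\prod_{i\leq r}\GL_{n_i}$. For admissible representations $\sigma_i$ of $\GL_{n_i}(\A_f)$, Mackey theory gives
\[
\dim\mathrm{Ind}(\sigma_1\otimes\dots\otimes\sigma_r)^{K_1(\qq)}=\sum_{\qq_1\cdots\qq_r=\qq}\ \prod_i\dim\sigma_i^{K_1(\qq_i)}.
\]
Indeed, it suffices to take $r=2$ and $\qq=\mathfrak p^m$. The $P$-orbits on primitive vectors $(v_1,v_2)$ modulo $\mathfrak p^m$ are classified by the valuation $j\in[0,m]$ of $v_1$, and the stabilizer projects onto $K_1(\mathfrak p^{m-j})\times K_1(\mathfrak p^j)$.

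At infinity, $\phi$ acts on the representation induced from $\sigma_\infty$ by the kernel $\sigma_\infty(\phi_{k,k',\lambda})$ on $\bK_\infty\times\bK_\infty$, where
\[
\phi_{k,k',\lambda}(m)=\int_{A_M\cap G^1_\infty}\int_{N_{P,\infty}}\phi(k^{-1}amuk')\,a^{\lambda+\rho_P}\d u\d a,\qquad m\in\prod_i\GL^1_{n_i,\infty}.
\]
The integrand of the lemma is therefore
\[
\sum_{\qq_1\cdots\qq_r=\qq}\iint\|R^M_{\rm disc}(\phi_{k,k',\lambda}\otimes e_{\qq_1}\otimes\dots\otimes e_{\qq_r})\|_\HS^2\d k\d k'.
\]
The hypothesis \eqref{eq:HS} bounds a linear map between Hilbert spaces, so it passes to tensor products, with a larger $l$. As $\prod\NN\qq_i^{n_i}\leq\NN\qq^{n-1}$, the last display is $\preccurlyeq\NN\qq^{n-1}\iint\|\phi_{k,k',\lambda}\|_\Lambda^2\d k\d k'$. We conclude by Plancherel in $\lambda$, Cauchy--Schwarz in $u$, and the Iwasawa decomposition.
\end{proof}

\begin{lemma}\label{lem:eis}
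We have $J(f\otimes e_\qq)-\tr R_{\rm disc}(f\otimes e_\qq)\preccurlyeq\NN\qq^{n-1}$.
\end{lemma}

\begin{proof}
Take one of the terms in (A2), and cover $i\ga_L^*$ by unit balls with bounded overlap. Let $\Pi_{\sigma,\tau}$ be the projection onto the $(\sigma,\tau)$-isotypic subspace. Let $S(\phi)$ be the supremum of $\|\Pi_{\sigma,\tau}I_P(\lambda,\phi\otimes e_\qq)\|_\HS$ over one ball. By (A3), this ball and this pair $(\sigma,\tau)$ contribute
\[
\ll(Q\mu)^\eps S(\phi_1)S(\phi_2^*)\ll(Q\Lambda)^\eps\big(S(\phi_1)+\Lambda^{-1/2}S(\mathcal L\phi_1)\big)S(\phi_2^*).
\]
Here we used $\mu^\eps\leq\Lambda^\eps(1+\Lambda^{-1/2}\mu)$ and the fact that $\mathcal L$ acts by $\mu$.

The operators are holomorphic in $\lambda$, so $S(\phi)^2$ is $\ll$ the integral of the squared norm over a larger complex ball. By Lemma~\ref{lem:ind}, the sum of $S(\phi)^2$ over all balls and all $(\sigma,\tau)$ is $\preccurlyeq\NN\qq^{n-1}\|\phi\|_\Lambda^2$. Apply Cauchy--Schwarz and increase $l$ by $2$.
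\end{proof}

\subsection{Residual contribution}
\begin{lemma}\label{lem:res}
We have $\tr R_{\rm res}(f\otimes e_\qq)\preccurlyeq\NN\qq^{n-1}$.
\end{lemma}

\begin{proof}
Embed a residual representation $\pi$ in the induced representation $I$ given by (A4). The eigenvectors of the positive operator $\pi(\phi*\phi^*\otimes e_\qq)$ with nonzero eigenvalue are smooth, so they are also eigenvectors in $I$. Weyl's inequality between eigenvalues and singular values gives
\[
\|\pi(\phi\otimes e_\qq)\|_\HS^2\leq\|I(\phi\otimes e_\qq)\|_\HS\,\|I(\phi^*\otimes e_\qq)\|_\HS .
\]
By Lemma~\ref{lem:ind} and holomorphy in $\lambda$, the sum over $\pi$ is $\preccurlyeq\NN\qq^{n-1}\|\phi\|_\Lambda^2$. Cauchy--Schwarz finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:global}}
Lemmas \ref{lem:geom}, \ref{lem:eis} and \ref{lem:res} give \eqref{eq:global}. The first two, with $f=\phi*\phi^*$ and $Q=2\NN\qq$, give \eqref{eq:HS}. For $n=1$ only Lemma~\ref{lem:geom} is needed, which starts the induction.\qed

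\section{Invariant distributions and the conductor}\label{sec:local}

This section is purely archimedean. The norms $\|\cdot\|_\Lambda$ are now taken on $G_\infty$, and $\eps$ is small.

\begin{prop}\label{prop:local}
Let $E$ be a conjugation invariant distribution on $G_\infty$ such that
\begin{equation}\label{eq:hyp}
|E(\phi_1*\phi_2)|\leq B^C\Lambda^\eps\|\phi_1\|_\Lambda\|\phi_2\|_\Lambda
\end{equation}
for all $B,\Lambda\geq2$ and all smooth $\phi_i$ supported in $G_\infty(B)$. Then, for smooth $f$ supported in $G_\infty(B)$ and all $Y\geq1$,
\[
E(f)\ll_\eps B^CY^{n-\frac12+C\eps}\,\big\|(1+\cIS/Y)^nh_f\big\|_2 .
\]
\end{prop}

\subsection{Passing to the Lie algebra}
View $G_\infty$ as an open subset of $\g=M_n(F\otimes\R)$. Put $\langle\xi,x\rangle=\tr_{F\otimes\R/\R}\tr(\xi x)$, $\psi_\xi(x)=e^{i\langle\xi,x\rangle}$ and $\hat f(\xi)=\int f\psi_{-\xi}$. For $\xi\in\g$ with eigenvalues $\xi_{v,j}$, and with $d_v=[F_v:\R]$, let
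\[
w(\xi)=\prod_{v,j}(1+|\xi_{v,j}|)^{d_v},\qquad
\beta(\xi)=\prod_v\prod_{i<j}(1+|\xi_{v,i}-\xi_{v,j}|)^{d_v}\leq w(\xi)^{n-1}.
\]
The normalized orbital integral $O_\Phi$ of a Schwartz function $\Phi$ is a function on a finite union $\cT$ of cones in Cartan subalgebras; see Appendix~\ref{app:real}. Let $\Xi\subset\cT$ be the set of points with coordinates in $\rho_0\Z$, where $\rho_0>0$ is a small constant.

Fix $B$. Let $\chi(g)=\prod_v\chi_0(B^n|\det g_v|)$, where $\chi_0$ is smooth, vanishes on $[0,\frac12]$ and equals $1$ on $[1,\infty)$. Then $\chi$ is invariant and equals $1$ on $G_\infty(B)$. The next proof shows that $\chi E$ is a tempered distribution on $\g$. Define $\widehat E$ by $\widehat E(\hat\phi)=E(\chi\phi)$.

Let $\mathcal H_r$ be the Hilbert space of functions on $\g$ with squared norm $\sum_{|\alpha|+|\alpha'|\leq r}\|x^\alpha\partial^{\alpha'}\phi\|_2^2$. Let $U(\xi)$ be the norm of the functional $\phi\mapsto E(\chi\phi\psi_\xi)$ on $\mathcal H_r$. For $g$ and $\zeta$ in fixed compact sets, and $\Phi$ supported within a bounded distance of $\xi$, we have
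\begin{equation}\label{eq:U}
U(g\xi g^{-1}+\zeta)\asymp U(\xi),\qquad \widehat E(\Phi)\ll U(\xi)\|\Phi\|_{C^r}.
\end{equation}

\begin{lemma}\label{lem:U}
For $r$ large in terms of $n$ and $F$, we have $\sum_{\xi\in\Xi}\beta(\xi)U(\xi)^2w(\xi)^{-n-C\eps}\ll_\eps B^C$.
\end{lemma}

\begin{proof}
Let $\mathbf Y=(Y_{v,j})$ with $Y_{v,j}\geq1$, and put $Y=\prod Y_{v,j}^{d_v}$. Let $\mathcal B_{\mathbf Y}$ be the box of $\xi\in\g$ such that the $j$-th row of $\xi_v$ has norm at most $Y_{v,j}$. We first show that
\begin{equation}\label{eq:box}
\int_{\mathcal B_{\mathbf Y}}U(\xi)^2\d\xi\ll B^CY^{n+C\eps}.
\end{equation}

Let $\phi$ be smooth and supported in $G_\infty(B')$. Let $a\in L^2(\mathcal B_{\mathbf Y})$ have norm $1$, and put $f=\phi\int a(\xi)\psi_\xi\d\xi$. Use the real basis of $\g$ formed by the matrices $Y_{v,j}^{-1}E_{ij}$ at each place, together with their multiples by $\sqrt{-1}$ at complex places. For such a matrix $X$ we have $\langle\xi,gX\rangle=\langle X\xi,g\rangle$, and $X\xi$ is bounded on $\mathcal B_{\mathbf Y}$. By Plancherel, a fixed monomial in the corresponding left-invariant vector fields sends $f$ to a function $f'$ with
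\[
\|f'\|_{L^2}\ll B'^{\,C}\|\phi\|_{C^C},\qquad\|f'\|_{H^l}\ll Y^lB'^{\,C}\|\phi\|_{C^C}.
\]

Write the Dirac mass on $\R$ as $\omega_0+\omega_1^{(l+2)}$, with $\omega_0,\omega_1\in C^l$ supported near $0$. Apply this along each subgroup $\exp\R X$ in turn. It expresses $f$ as a sum of $O(1)$ terms $f'*\omega$. In coordinates of the second kind, $\omega$ is a product of dilates of $\omega_0$ and $\omega_1$ times a smooth Jacobian. So $\|\omega\|_{L^2}\ll Y^{n/2}$ and $\|\omega\|_{H^l}\ll Y^{n/2+l}$. By approximation \eqref{eq:hyp} applies to $f'*\omega$. Taking $\Lambda=2Y^{2l}$ and then the supremum over $a$, we obtain
\[
\int_{\mathcal B_{\mathbf Y}}|E(\phi\psi_\xi)|^2\d\xi\ll B'^{\,C}Y^{n+C\eps}\|\phi\|_{C^C}^2 .
\]

Now let $\phi$ be a Schwartz function on $\g$. The part of $\chi\phi$ where $\|g\|\asymp2^j$ is supported in $G_\infty(B')$ with $B'\ll(2^jB)^n$. Summing over $j$, the same bound holds for $E(\chi\phi\psi_\xi)$, with right-hand side $B^CY^{n+C\eps}\|\phi\|_{\mathcal H_C}^2$. For large $r$ the inclusion $\mathcal H_r\subset\mathcal H_C$ is Hilbert--Schmidt, and summing over an orthonormal basis gives \eqref{eq:box}.

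Let $\xi\in\Xi$ lie in $\mathfrak t_M^+$. After conjugating by a permutation matrix, its blocks have decreasing modulus at each place. Take powers of two $Y_{v,j}\asymp1+|\xi_{v,j}|$, so that $Y\asymp w(\xi)$. Let $P=MN_P$ be block upper triangular. Let $V_\xi$ be the set of all
\[
u(m\zeta m^{-1}+X)u^{-1},\qquad\zeta\in\mathfrak t_M^+,\quad\|\zeta-\xi\|\leq1,
\]
with $m\in M$, $u\in N_P$ and $X\in\bar{\mathfrak n}_P$ in fixed compact neighbourhoods of the neutral elements. Left multiplication by $u$ adds later rows to earlier ones, so $V_\xi\subset\mathcal B_{C\mathbf Y}$. By \eqref{eq:U}, $U\asymp U(\xi)$ on $V_\xi$. Comparing eigenvalues shows that the sets $V_\xi$ have bounded overlap.

The map $(u,Z,X)\mapsto u(Z+X)u^{-1}$ on $N_P\times\mathrm{Lie}(M)\times\bar{\mathfrak n}_P$ has bounded degree and Jacobian $|D(Z)/D_M(Z)|^{1/2}$. Weyl's integration formula for $M$ now gives
\[
\vol V_\xi\gg\int_{\|\zeta-\xi\|\leq1}|D(\zeta)D_M(\zeta)|^{1/2}\d\zeta\gg\beta(\xi).
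\]
So the sum of $\beta(\xi)U(\xi)^2$ over the $\xi$ with a given $\mathbf Y$ is $\ll B^CY^{n+C\eps}$. Sum over $\mathbf Y$.
\end{proof}

\subsection{Localizing orbital integrals}
Let $\dist(\zeta,\xi)$ be the least $\rho$ such that, at each place, the eigenvalues of $\zeta$ and $\xi$ can be matched with differences at most $\rho$. Put $\cT_\xi=\{\zeta\in\cT:\dist(\zeta,\xi)\leq2n\}$.

\begin{lemma}\label{lem:loc}
There is $m=m(n,F)$ such that, for $\Phi\in C_c^\infty(\g)$,
\[
\widehat E(\Phi)\ll\sum_{\xi\in\Xi}\beta(\xi)U(\xi)\|O_\Phi\|_{C^m(\cT_\xi)}.
\]
\end{lemma}

\begin{proof}
\emph{An invariant partition of unity.} For $\xi\in\Xi$, let $S_v\subset\C$ be the set of points at distance between $\frac12$ and $2$ from the spectrum of $\xi_v$. Let $\vartheta\geq0$ be smooth, equal to $1$ near $0$ and zero on $[\frac12,\infty)$. Integrating with respect to area, put
\[
\vartheta_\xi(\zeta)=\vartheta\Big(\sum_v\int_{S_v}\Big|\frac{\det(z-\zeta_v)}{\det(z-\xi_v)}-1\Big|^2\Big).
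\]
This is a smooth invariant function on $\g$. On its support, the mean value inequality shows that the integrand is less than $1$ at distance $1$ from the spectrum. Rouch\'e's theorem then gives $\dist(\zeta,\xi)\leq2n$. Writing the quotient as a product over matched eigenvalues, we see that the derivatives of $\vartheta_\xi|_\cT$ are bounded uniformly in $\xi$, and that $\vartheta_\xi=1$ when $\dist(\zeta,\xi)$ is small. For small $\rho_0$ it follows that $\sum_\xi\vartheta_\xi\asymp1$.

It therefore suffices to prove $\widehat E(\Phi)\ll\beta(\xi)U(\xi)\|O_\Phi\|_{C^m}$ when $\Phi$ is supported where $\dist(\cdot,\xi)\leq2n$.

\emph{Descent.} Fix a rapidly increasing sequence $1=r_1<r_2<\cdots$, depending only on $n$ and $F$. For some $i\leq C$, no difference of two eigenvalues of any $\xi_v$ has modulus in $(r_i,r_{i+1}]$. The eigenvalues then fall into clusters of diameter at most $r_i$. Replace each eigenvalue by the mean of its cluster. At real places complex conjugation permutes the clusters, so we obtain an element $\xi_1$ of the same Cartan subalgebra, with $\|\xi_1-\xi\|\ll r_i$.

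The centralizer $\gl$ of $\xi_1$ is one of finitely many products of matrix algebras. As $\xi_1$ is normal, the inverse of $\mathrm{ad}\,\xi_1$ on $\gl^\perp$ has norm $\ll1/r_{i+1}$. Put $j(Z)=|\det(\mathrm{ad}(\xi_1+Z)|\gl^\perp)|^{1/2}$ for $Z\in\gl$. By Harish-Chandra descent there is $\phi\in C_c^\infty(\gl)$, supported on elements of spectral radius at most $r_i+2n+1$, such that
\begin{equation}\label{eq:descent}
\int_\g\Phi\,\Theta=\int_\gl j(Z)\phi(Z)\Theta(\xi_1+Z)\d Z
\end{equation}
for all continuous invariant $\Theta$. By Weyl's integration formula, $O_\phi(Z)$ equals $O_\Phi(\xi_1+Z)$ in this range, up to normalizations of measures.

The right side of \eqref{eq:descent} depends only on $O_\phi$. By (B2) we may thus replace $\phi$ by a function supported in a ball of radius $R_i$, depending only on $r_i$, with $\|\phi\|_{C^r}\ll\|O_\Phi\|_{C^m}$. We choose $r_{i+1}$ large in terms of $r_i$ and $R_i$. Then $j$ and its derivatives are $\ll\beta(\xi)$ on this ball.

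\emph{Lifting back.} For $X'\in\gl^\perp$ with $\|X'\|\leq1$, let $X\in\gl^\perp$ solve $[X,\xi_1]=X'$. For $\|Z\|\leq R_i+1$, consider
\[
(X',Z)\longmapsto(1+X)(\xi_1+Z)(1+X)^{-1}=\xi_1+Z+(X'+[X,Z])(1+X)^{-1}.
\]
Since $\|X\|\ll\|X'\|/r_{i+1}$, this map is $C^1$-close to $\xi_1+Z+X'$ and has bounded derivatives. It is therefore a diffeomorphism onto its image, with bounds independent of $\xi$.

Let $\omega$ be a fixed smooth probability density in the open unit ball of $\gl^\perp$. Let $\Phi_1$ be the density of the image of $\omega(X')j(Z)\phi(Z)\d X'\mathrm dZ$. It is supported within $O(1)$ of $\xi$, and $\|\Phi_1\|_{C^r}\ll\beta(\xi)\|O_\Phi\|_{C^m}$. By \eqref{eq:descent} we have $O_{\Phi_1}=O_\Phi$, so $\widehat E(\Phi_1)=\widehat E(\Phi)$ by (B2). Now apply \eqref{eq:U}.
\end{proof}

\subsection{From characters to orbital integrals}
\begin{lemma}\label{lem:char}
Let $f$ be smooth and supported in $G_\infty(B)$. For $j\in\{0,n\}$ and $|\alpha|\leq C$,
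\[
\|w^j\partial^\alpha O_{\hat f}\|_{L^2(\cT)}\ll B^C\|\cIS^jh_f\|_2 .
\]
\end{lemma}

\begin{proof}
By parabolic descent (B1), $O_{\hat f}$ is obtained from $O_f$ by tensor products of transforms attached to the blocks. Blocks of size one give Fourier transforms. By \eqref{eq:lie}, blocks of size two give Fourier, sine and Laplace transforms. All are bounded on $L^2$. A derivative multiplies $O_f$ by a coordinate, which is $O(B)$ on its support, and may turn a sine into a cosine. Hence
\begin{equation}\label{eq:L2}
\|\partial^\alpha O_{\hat f}\|_2\ll B^C\|O_f\|_2.
\end{equation}

For each embedding $F\to\C$ choose $j$ coefficients of the corresponding characteristic polynomial, and let $p$ be the product of all of them. The Mahler measure of a polynomial is comparable to its largest coefficient, so $w^j\asymp\sum_p|p|$. Each $p$ has degree at most $j$ in each of the $n[F:\Q]$ eigenvalues, so its derivatives on $\cT$ are $\ll w^j$. By the Leibniz rule and induction on $\alpha$, it suffices to bound $\partial^\alpha(pO_{\hat f})$. Apply \eqref{eq:L2} to $p(\partial)f$ and use $O_{p(\partial)f}=p(\partial)O_f$. We are left to show that $\|p(\partial)O_f\|_2\ll B^C\|\cIS^jh_f\|_2$.

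On the support of $O_f$ every eigenvalue $z$ satisfies $B^{-1}\leq|z|\leq B$. At the cost of $B^C$ we may thus ignore powers of the block determinants. We may also replace $p(\partial)$ by monomials of degree at most $j$ in each operator $z\partial_z$. By (B1), $O_f$ is obtained from $h_f$ by tensor products of the inversion formulae for the blocks, so it is enough to treat one block.

For a block of size one the claim is the Mellin--Plancherel formula. For a block of size two, use \eqref{eq:group} with $z=re^{i\theta}$, and Plancherel in $t$. On the discrete series terms our monomial produces a factor $\ll(k+|t|)^{2j}$, and Parseval in $\theta$ applies. For $|y|\geq1$, the kernel $r^{-2it}K_\delta(y,\theta)$ is a combination of
\[
r^{-2it}e^{-2|y|\theta}\quad\text{and}\quad r^{-2it}e^{-2|y|(\pi-\theta)}
\]
with bounded coefficients. On each of these, $z\partial_z$ and $\bar z\partial_{\bar z}$ act by $-i(t+y)$ and $-i(t-y)$, in some order. The differentiated kernel is therefore
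\[
\ll(1+|t+y|)^j(1+|t-y|)^je^{-2|y|\min(\theta,\pi-\theta)},
\]
and this is clear for $|y|\leq1$ too. The first two factors are $\asymp\cIS^j$. The last is dominated by two Laplace kernels, which are bounded on $L^2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}
Put $\gamma=n-\frac12+C\eps\leq n$. Combine Lemmas \ref{lem:U} and~\ref{lem:loc} by Cauchy--Schwarz, using $\beta\leq w^{n-1}$ and Sobolev's inequality on $\cT$. This gives
\[
\widehat E(\Phi)\ll_\eps B^C\sum_{|\alpha|\leq C}\|w^\gamma\partial^\alpha O_\Phi\|_2 .
\]
Both sides are continuous on the Schwartz space, so we may take $\Phi=\hat f$, for which $\widehat E(\hat f)=E(f)$. Finally $w^\gamma\leq Y^\gamma(1+(w/Y)^n)$, and Lemma~\ref{lem:char} applies.\qed

\section{Conductor zeta function}\label{sec:zeta}

\subsection{Slowly decaying test functions}
For a spectral function $h$ put
\[
E_\qq(h)=\sum_{\pi\in\FF_n}\dim\pi_f^{K_1(\qq)}h(\pi_\infty)-\vol[G]\,\varphi_n(\qq)\int h\d m^{\rm pl}_\infty .
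\]
Integration over $A_G$ is a homomorphism $C_c^\infty(G_\infty)\to C_c^\infty(G^1_\infty)$, which increases our norms by at most $B^C$. By Proposition~\ref{prop:global}, for any $|a_\qq|\leq1$ the distribution $f\mapsto Q^{-n-\eps}\sum_{\NN\qq\leq Q}a_\qq E_\qq(h_f)$ satisfies \eqref{eq:hyp}, up to a constant. Hence
\begin{equation}\label{eq:combined}
\sum_{\NN\qq\leq Q}|E_\qq(h_f)|\ll_\eps B^CQ^{n+\eps}Y^{n-\frac12+\eps}\|(1+\cIS/Y)^nh_f\|_2 .
\end{equation}

\begin{prop}\label{prop:h}
There is $A_0>1$ such that the following holds, with $\eta$ as in Theorem~\ref{thm1}. Let $A>\theta_n$ and $\sigma>n$. If $h$ is holomorphic and $|h|\leq\cIS^{-\sigma}$ in the tube of width $A$, then $E_\qq(h)$ converges absolutely and
\[
\sum_{\NN\qq\leq Q}|E_\qq(h)|\ll_{A,\sigma,\eps}Q^{n+1-\eta+\eps}.
\]
\end{prop}

\begin{proof}
We may assume $\sigma\leq n+1$. Take $\omega\in C_c^\infty(-1,1)$ with $\sum_{z\in\Z}\omega(x-z)=1$. For an integer $R\geq0$, define $h_R$ by multiplying the Fourier transform of $h(\delta,\cdot)$ by $\sum_{|z|_1=R}\prod_j\omega(x_j-z_j)$, the sum being over integer vectors. Then $h_R$ is an entire spectral function of exponential type $O(R+1)$, and $h=\sum h_R$.

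Suppose that $|h|\leq W$ in the tube of width $A$, where $W(\delta,\nu+\nu')\ll W(\delta,\nu)(1+|\nu'|)^{O(1)}$. Write each term of $h_R$ as a convolution in $\nu$, and shift the $j$-th contour according to the sign of $z_j$. For any $A'<A$ and $b\geq0$ this gives
\begin{equation}\label{eq:hR}
h_R\ll e^{-(A'-b)R}\,W\qquad\text{for }|\Im\nu_j|\leq b .
\end{equation}

\emph{Wide tubes.} Let $A=A_0$, to be chosen, and suppose first that $h$ is supported on finitely many $\delta$. Put $m=2n+2$. Choose $a$ so large that $|\arg c_a|\leq\pi/4m$ in the tube, and let $\rho_Y=\exp(-(c_a/Y)^m)$. Put $h^1=h\rho_1$, and $h^Y=h(\rho_Y-\rho_{Y/2})$ for $Y=2,4,\dots$ Each $h^Y$ decreases rapidly, and
\[
h^Y\ll W_Y=\cIS^{-\sigma}\min(\cIS/Y,Y/\cIS)^m,\qquad\|(1+\cIS/Y)^nW_Y\|_2\ll Y^{\frac12-\sigma+\eps}.
\]
By (B4), $h^Y_R=h_f$ for some $f$ supported in $G_\infty(e^{C(R+1)})$. So \eqref{eq:combined} and \eqref{eq:hR} give
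\[
\sum_{\NN\qq\leq Q}|E_\qq(h_R^Y)|\ll Q^{n+\eps}e^{(C+1-A_0)R}\,Y^{n-\sigma+2\eps}.
\]
Take $A_0=C+2$. The sum of the right side over $R$ and $Y$ is then $\ll Q^{n+\eps}$, uniformly in the finite set of $\delta$.

It remains to justify the summation. For fixed level and $\delta$ the cuspidal spectrum grows polynomially, so $E_\qq(h^Y)=\sum_RE_\qq(h^Y_R)$. For $h=c_a^{-\sigma}$ every $h^Y$ is nonnegative on the cuspidal and tempered spectra. Monotone convergence in $Y$ and in the set of $\delta$ gives
\begin{equation}\label{eq:upper}
\sum_{\NN\qq\leq Q}\sum_\pi\dim\pi_f^{K_1(\qq)}\cIS(\pi_\infty)^{-\sigma}\ll Q^{n+1}.
\end{equation}
Dominated convergence now proves the proposition for all $h$ when $A\geq A_0$.

\emph{Narrow tubes.} Let $\theta_n<A'<A<A_0$. Apply the previous case to $\sum_{R\leq R_0}h_R$, and bound the rest trivially by \eqref{eq:upper}. Using \eqref{eq:hR} with $b=A_0$ and with $b=\theta_n$, we obtain the bound
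\[
Q^{n+\eps}e^{(A_0-A')R_0}+Q^{n+1}e^{-(A'-\theta_n)R_0}.
\]
Choose $e^{(A_0-\theta_n)R_0}=Q$, and $A'$ close to $A$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
By \eqref{eq:new} and \eqref{eq:upper}, for $\Re s>n+1$ we have
\[
\zeta_F(s)^nZ(s)=\vol[G]\frac{\zeta_F(s-n)}{\zeta_F(s)}\int c^{-s}\d m^{\rm pl}_\infty+\sum_\qq\frac{E_\qq(c^{-s})}{\NN\qq^s}.
\]
Write $s=\sigma+it$. In any tube narrower than $A$ we have $c^{-s}\ll e^{O(|t|)}\cIS^{-\sigma}$. By Proposition~\ref{prop:h}, the last sum converges locally uniformly for $\sigma>n+1-\eta$, and is $\ll e^{O(|t|)}$ in closed vertical strips. This proves (1).

For (2), start from
\begin{equation}\label{eq:mellin}
N^\Delta(X)=\frac1{2\pi i}\int_{(n+2)}Z(s)X^se^{\Delta^2(s-n-1)^2/2}\,\frac{\mathrm ds}s .
\end{equation}
Shift the contour to $\sigma=n+1-\eta+\eps$, and note that $\int e^{O(|t|)-\Delta^2t^2/2}\d t\ll e^{\kappa/\Delta^2}$.

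For (3), let $D(u)=e^{-(n+1)u}N(e^u)-\mathscr C$. It is bounded, since $N\ll N^1$. Apply (2) with $\Delta^{-2}=\kappa^{-1}\eps\log X$. If $L$ is large in terms of $\eps$, the range $|\Delta y|>L$ carries Gaussian mass $O(X^{-1})$. Thus a weighted average of $D$ over $|u-\log X-L|\leq L$ is $O(X^{-\eta+2\eps})$, and likewise over $|u-\log X-3L|\leq L$.

So there are $u_1\leq u_2$ in $[\log X,\log X+4L]$ with $D(u_1)\geq-X^{-\eta+3\eps}$ and $D(u_2)\leq X^{-\eta+3\eps}$. The only discontinuities of $D$ are upward jumps. Hence $|D|\leq X^{-\eta+3\eps}$ somewhere in $[u_1,u_2]$.\qed

\section{The $\GL_2$ case over $\Q$}\label{sec:GL2}

We prove Theorem~\ref{thm2}. Let $h(\nu)=(a^2+\nu^2)^{-s}$ and $g(x)=\frac1{2\pi}\int h(\nu)e^{i\nu x}\d\nu$. Call a function \emph{regular} if it is holomorphic for $\sigma>\frac12$ and $\ll e^{O(|t|)}$ in closed vertical strips there. In this half-plane,
\begin{equation}\label{eq:g}
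g(x)\ll e^{O(|t|)}e^{-(1-\eps)|x|},\qquad g(0)=\frac{a^{1-2s}\,\Gamma(s-\frac12)}{2\sqrt\pi\,\Gamma(s)}\neq0 .
\end{equation}
By \eqref{eq:new} we have $\zeta(s)^2Z(s)=\sum_qq^{-s}T_q(s)$. Here $T_q(s)$ is the sum of $c(\pi_\infty)^{-s}$ over bases of the holomorphic cusp forms of weight $k\geq2$ and the Maass cusp forms of weight $k=0,1$ on $\Gamma_1(q)$. We use Selberg's trace formula in weights $0$ and $1$; see \cite{He} and \cite[Theorem~10.2]{Iw}.

\subsection{Eisenstein contribution}
Let $q\geq5$, so that $\Gamma_1(q)$ is torsion free with regular cusps. Let $\mathcal F(q)$ be the set of triples $(\chi_1,\chi_2,m)$ with $\chi_i$ primitive of conductor $q_i$ and $mq_1q_2\mid q$. Let $\mathcal F_k(q)$ be the subset where $\chi_1\chi_2(-1)=(-1)^k$. Each $\mathcal F_k(q)$ has as many elements as there are cusps.

The scattering determinant in weight $k\in\{0,1\}$ is a constant multiple of $\mathcal D_k(1-u)/\mathcal D_k(u)$, where
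\[
\mathcal D_k(u)=\prod_{\mathcal F_k(q)}\Big(\frac{qq_2}\pi\Big)^u\,\Gamma\Big(u+\frac k2\Big)L(2u,\chi_1\chi_2)\prod_{p\mid m}\big(1-\chi_1\chi_2(p)p^{-2u}\big).
\]
For $k=0$ this is due to Huxley \cite{Hu}. For both weights it follows from the basis $E_{\chi_1,\chi_2}(mz,u)$ of \cite{Yo}, as we now indicate. After multiplication by $(q_2/\pi)^u\Gamma(u+\frac k2)L(2u,\chi_1\chi_2)$, these series are permuted by $u\mapsto1-u$, up to constants. For fixed characters, their leading coefficients at the cusps of denominator $q_2m'$ form, up to factors independent of $u$, the matrix
\[
q^u\big(\chi_1(d)\chi_2(e)(de)^{-u}\big)_{m,m'},\qquad d/e=m'/m\ \text{in lowest terms}.
\]
This matrix is a tensor product over primes, with determinant $\prod_mq^u\prod_{p\mid m}(1-\chi_1\chi_2(p)p^{-2u})$.

At $u=\frac12$ the scattering matrix exchanges $(\chi_1,\chi_2)$ with $(\bar\chi_2,\bar\chi_1)$, and acts by $-1$ when $\chi_1=\bar\chi_2$. Each such triple thus contributes $h(0)/4$ to $T_q$ through the trace. It contributes a further $-h(0)/2$ through the pole of $L(2u,\chi_1\chi_2)$, when we expand $L'/L$ in a Dirichlet series.

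We also have $\dim S_k(\Gamma_1(q))=\frac{k-1}{24}\varphi_2(q)-\frac14|\mathcal F(q)|+\mathbf 1_{k=2}$. Altogether, for $\sigma>1$,
\begin{multline}\label{eq:Tq}
T_q(s)=\frac\pi6\varphi_2(q)I(s)+H_q(s)+4^{-s}-h(i/2)\\
+\sum_{\mathcal F(q)}\Big(b_0(s)-g(0)\log(qq_2)-\frac{h(0)}4\mathbf 1_{\chi_1=\bar\chi_2}+2\sum_{p\nmid m}\sum_{j\geq1}\frac{\log p}{p^j}\chi_1\chi_2(p^j)g(2j\log p)\Big).
\end{multline}
Here $H_q$ is the hyperbolic term. The function $b_0$ is regular and independent of $q$; it collects the parabolic terms, the gamma factors and $-\frac14\sum_{k\geq2}k^{-2s}$. Finally
\[
I(s)=\frac1{4\pi}\int_\R h(\nu)\nu(\tanh\pi\nu+\coth\pi\nu)\d\nu+\frac1{4\pi}\sum_{k\geq2}\frac{k-1}{k^{2s}},
\]
and $(s-1)I(s)$ is regular.

\subsection{Summing over the levels}
For $q\leq4$, Selberg's Weyl law with remainder $O(T\log T)$ shows that $(s-1)T_q(s)$ is regular. The same holds for the right side of \eqref{eq:Tq}. So we may use \eqref{eq:Tq} for all $q$, up to an error of this type.

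The term $H_q$ is majorized by $\sum_\gamma F_q(\gamma)N_\gamma^{-1/2}|g(\log N_\gamma)|\log N_\gamma$. Here $\gamma$ runs over the hyperbolic classes of $\mathrm{SL}_2(\Z)$, $N_\gamma$ is the norm, and $F_q(\gamma)$ counts the points of order $q$ in $(\Q/\Z)^2$ fixed by $\gamma$. The fixed points form a group of order $d=|\tr\gamma-2|\ll N_\gamma^{1/2}$. Hence $F_q(\gamma)$ vanishes unless $q\mid d$, and is at most $\min(q^2,d)\leq q^{1/2}d^{3/4}$. By \eqref{eq:g}, $\sum q^{-s}H_q(s)$ is majorized by $e^{O(|t|)}\sum_\gamma N_\gamma^{-9/8+\eps}$. It is regular by the prime geodesic theorem.

Orthogonality of characters gives
\[
\sum_qq^{-s}\sum_{\mathcal F(q),\ p\nmid m}\chi_1\chi_2(p^j)=\frac1{1-p^{-s}}\Big(\sum_{d\mid p^j-1}\frac{\varphi_1(d)}{d^s}\Big)^2 .
\]
The right side is $\ll p^{j(1+\eps)}$ for $\sigma>\frac12$. By \eqref{eq:g} the sum over primes in \eqref{eq:Tq} contributes a regular function.

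Primitive characters are counted by $\mathcal P(s)=\zeta(s-1)/\zeta(s)^2$. So the weights $1$, $-\log(qq_2)$ and $\mathbf 1_{\chi_1=\bar\chi_2}$ on $\mathcal F(q)$ have the Dirichlet series $\zeta^2\mathcal P^2$, $(\zeta^2\mathcal P^2)'+\zeta^2\mathcal P\mathcal P'$ and $\zeta(s)^2\mathcal P(2s)$. We conclude that
\begin{multline}\label{eq:Z2}
Z(s)=\frac\pi6\frac{\zeta(s-2)}{\zeta(s)^3}I(s)+\frac{\zeta(s-1)^2}{\zeta(s)^4}\Big(b_0(s)+3g(0)\frac{\zeta'}\zeta(s-1)-4g(0)\frac{\zeta'}\zeta(s)\Big)\\
-\frac{a^{-2s}}4\frac{\zeta(2s-1)}{\zeta(2s)^2}+\frac{b_1(s)}{(s-1)\zeta(s)^2},
\end{multline}
with $b_1$ regular.

\subsection{Proof of Theorem \ref{thm2}}
By \eqref{eq:Z2}, $Z(s)$ continues to $\sigma>\frac12$. It has a simple pole at $3$, a pole at $2$ with leading term $-\frac34a^{-3}\zeta(2)^{-4}(s-2)^{-3}$, and a simple pole at $1$ with residue $-9/(2\pi^4a^2)$. Any other pole is a zero of $\zeta$. Conversely, a zero $\rho$ of order $m$ with $\Re\rho>\frac12$ is a pole of order exactly $4m+1$, because $g(0)\zeta(\rho-1)\neq0$.

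In \eqref{eq:mellin}, move the part $|t|\leq\log X$ of the contour to $\sigma=1-2b/\log\log X$, inside the classical zero-free region. The Gaussian factor makes the rest negligible, and the asymptotic formula follows. Under the Riemann hypothesis we may move the whole contour to $\sigma=\frac12+\eps$. Conversely, if the remainder is $O(X^{1/2+\eps})$, the Mellin transform of $N^\Delta$ has no poles in $\sigma>\frac12$ other than $1,2,3$. Then $\zeta$ has no zeros there.\qed

\section{Sharp counts}\label{sec:sharp}

\subsection{Proof of Theorem \ref{thm3}(1)}
Let $F=\Q(i)$. For $\qq\nmid2$ there are $\varphi_1(\qq)/4$ Hecke characters of conductor dividing $\qq$ with $\chi_\infty=(z/|z|)^k$. So, on a line $\sigma\in(1,2)$,
\[
Z(s)=\frac{\zeta_F(s-1)}{4\zeta_F(s)^2}\sum_{k\in\Z}c_k^{-s}+O(1),\qquad c_k=(2\pi)^{-2}\exp\Big(2\frac{\Gamma'}\Gamma\Big(\frac{1+|k|}2\Big)\Big).
\]
We have $\frac{\Gamma'}\Gamma(x+\frac12)>\log x$ and $\frac{\Gamma'}\Gamma(\frac12)<-\log4$. Thus $\sum_{k\neq0}c_0/c_k<\zeta(2)/2<1$, and $|\sum c_k^{-s}|\gg1$.

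Suppose the error is $O(X^\theta)$, and take $\max(1,\theta)<\sigma<\frac54$. By Plancherel, $Z(s)/s$ is square integrable on this line. But the functional equation gives $|\zeta_F(s-1)|\asymp t^{3-2\sigma}|\zeta_F(2-\sigma+it)|$ for large $t$, and the mean value of $\zeta_F(2-\sigma+it)$ on $[T,2T]$ tends to $1$. Hence $\int_T^{2T}|Z(s)/s|^2\d t\gg T^{5-4\sigma}$, a contradiction.\qed

\subsection{Proof of Theorem \ref{thm3}(2)}
Definition 4.1 of \cite{BLM} asks that $c(\nu)$ be even, holomorphic and nonzero in a strip wider than $|\Im\nu|\leq\frac12$, positive on the unitary spectrum, and $\asymp(1+|\nu|)^2$ for real $\nu$. Let $\mathcal E$ be the set of even entire functions $\phi$ with $\phi(\R)\subset[-1,1]$. It is a complete metric space under locally uniform convergence, and each $c_\phi=(1+\nu^2)e^{\phi(\nu)}$ satisfies that definition.

The constant $\mathscr C_\phi$ and the finite sum $R_\phi(X)=4X^{-4}\sum_\pi\max(X-c_\phi(\pi),0)$ are continuous in $\phi$. If every $c_\phi$ admitted a power saving, $\mathcal E$ would be the union of the closed sets
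\[
\mathcal E_m=\{\phi:|R_\phi(X)-\mathscr C_\phi|\leq mX^{-1/m}\text{ for all }X\geq1\}.
\]
By Baire's theorem, some $\mathcal E_m$ contains all $\phi\in\mathcal E$ close to some $\phi_0$ on a disc $|\nu|\leq T$, with $T\geq1$. After scaling $\phi_0$ slightly, we may assume $|\phi_0|\leq1-\alpha$ on $\R$, with $\alpha>0$.

Fix $X$ and let $J=\{y\in\R:3T\leq|y|\leq3T+1\}$. Only finitely many real spectral parameters can contribute to $R_\phi(X)$ as $\phi$ ranges over $\mathcal E$. Remove small symmetric neighbourhoods of them from $J$ to get $J'$, and put
\[
\phi_L(\nu)=\phi_0(\nu)+\alpha\sqrt{L/\pi}\int_{J'}e^{-L(\nu-y)^2}\d y\ \in\mathcal E .
\]
As $L\to\infty$, $\phi_L$ tends to $\phi_0$ uniformly on the disc and at these parameters. It tends to $\phi_0+\alpha\mathbf 1_{J'}$ almost everywhere on $\R$. Therefore $|R_{\phi_0}(X)-\mathscr C_{\phi_0+\alpha\mathbf 1_{J'}}|\leq mX^{-1/m}$. Shrink the neighbourhoods and then let $X\to\infty$. We get $\mathscr C_{\phi_0+\alpha\mathbf 1_J}=\mathscr C_{\phi_0}$, which is false since $J$ has positive Plancherel measure.\qed

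\appendix

\section{Arthur's trace formula}\label{app:TF}

Let $f\in C_c^\infty(G_\infty^1)$. Let $J^t$ be Arthur's distribution with truncation parameter $t\rho^\vee$, let $J=J^0$, and let $[G]_t$ be the corresponding truncated quotient. The complement of $[G]_t$ has volume $\ll e^{-t/C}$. For $P=MN_P$, let $I_P(\lambda)$ be the representation induced from the discrete spectrum of $M$. We abbreviate $(\ga_M^G)^*$ to $\ga_M^*$.

\smallskip\noindent\textbf{(A1)} \cite[Theorems 3.1 and 5.1]{FL16}. The function $J^t(f\otimes e_\qq)$ is a polynomial in $t$ of degree less than $n$. For $t\geq C$ it differs from
\[
\int_{[G]_t}\sum_{\gamma\in G(F)}(f\otimes e_\qq)(x^{-1}\gamma x)\d x
\]
by $O(\NN\qq^Ce^{-t/C})$ times an $L^1$-Sobolev norm of $f$ of fixed order.

\smallskip\noindent\textbf{(A2)} \cite{FLM11}. The difference $J(f\otimes e_\qq)-\tr R_{\rm disc}(f\otimes e_\qq)$ is a fixed finite linear combination of absolutely convergent integrals
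\[
\int_{i\ga_L^*}\tr\big(\mathcal M_L(P,\lambda)M(P,w)I_P(\lambda,f\otimes e_\qq)\big)\d\lambda,\qquad P\neq G,\quad L\supset M.
\]
Consider the isotypic subspaces for a discrete representation $\sigma$ of $M$ and a $\bK_\infty$-type $\tau$. The operator $\mathcal M_L(P,\lambda)$ preserves them. The operator $M(P,w)$ is unitary, permutes them, and commutes with $I_P(\lambda)$.

\smallskip\noindent\textbf{(A3)} The Laplacian $\mathcal L=1-\Omega+2\Omega_{\bK_\infty}$, formed from the Casimir operators, acts on the $(\sigma,\tau)$-subspace by a scalar $\mu$. For unitary $\lambda$ it dominates $1+\|\lambda\|^2$ and both Casimir eigenvalues, and varies by a bounded factor on unit balls. The operator norm of $\mathcal M_L(P,\lambda)$ on the $K_1(\qq)$-fixed part of this subspace has integral $\ll\log^C(2\mu\NN\qq)$ over any unit ball of $i\ga_L^*$. This rests on properties (TWN+) and (BD), known for $\GL_n$ \cite{FL17,FLM15}; for this localized form see \cite[\S5]{JK}.

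\smallskip\noindent\textbf{(A4)} \cite{MW}. The residual representations occur with multiplicity one, and are indexed by the $\sigma\in\FF_m$ with $m\mid n$, $m<n$. Let $P$ be of type $(m,\dots,m)$. The constant term embeds the representation attached to $\sigma$ in the $\sigma\otimes\dots\otimes\sigma$ component of $I_P(\lambda_P)$, where $\lambda_P\in\ga_M^*$ depends only on $P$.

\section{Harmonic analysis at infinity}\label{app:real}

Let $M$ run over the block diagonal Levi subgroups of $G_\infty$ with blocks of size one, or of size two at real places. Let $\mathfrak t_M^+\subset\mathrm{Lie}(M)$ consist of the matrices whose blocks of size two are $\left(\begin{smallmatrix}x&-y\\y&x\end{smallmatrix}\right)$ with $y>0$, and put $\cT=\coprod_M\mathfrak t_M^+$. Write $D$ and $D_M$ for the Weyl discriminants of $\g$ and $\mathrm{Lie}(M)$. For regular semisimple $\xi$, put
\[
O_\Phi(\xi)=|D(\xi)|^{1/2}\int_{G_\infty/G_{\infty,\xi}}\Phi(g\xi g^{-1})\d g .
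\]

\noindent\textbf{(B1)} Harish-Chandra; see \cite{Va,Kn}. The map $\Phi\mapsto O_\Phi$ is continuous from the Schwartz space of $\g$ to that of the closure of $\mathfrak t_M^+$. For an invariant polynomial $p$ we have $O_{p(\partial)\Phi}=p(\partial)O_\Phi$ on the regular set. On $\mathrm{Lie}(M)$, $O_\Phi$ is the normalized $M$-orbital integral of
\[
\Phi_M(Z)=\int_{\bK_\infty}\int_{\mathfrak n_P}\Phi(k(Z+X)k^{-1})\d X\d k .
\]
The map $\Phi\mapsto\Phi_M$ commutes with the Fourier transform. For $f\in C_c^\infty(G_\infty)$, the function $f_M$ is the usual constant term up to powers of the block determinants, so it computes the traces of $f$ on induced representations.

\smallskip\noindent\textbf{(B2)} Bouaziz \cite{Bou}. Let $\gl$ be a product of real and complex matrix algebras. An invariant distribution on $\gl$ kills every $\phi\in C_c^\infty(\gl)$ with $O_\phi=0$. The functions $O_\phi$ are characterized by smoothness, support and jump conditions. In particular, those supported on elements of spectral radius at most $\rho$ form a Fr\'echet space under the $C^m$ norms on the regular parts of the Cartan subalgebras.

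Baire's theorem and the open mapping theorem then give $R=R(\rho)$ with the following property. For each $r$ there is $m$ such that every element $O$ of this space equals $O_\phi$, for some $\phi$ supported in $\|Z\|\leq R$ with $\|\phi\|_{C^r}\ll\|O\|_{C^m}$.

\smallskip\noindent\textbf{(B3)} The case of $\GL_2(\R)$; see \cite{Ro} and \cite[Chapters X, XI]{Kn}. We denote classes by their eigenvalues, and the $\gamma_\bullet$ are absolute constants. For $y>0$,
\begin{equation}\label{eq:lie}
O_{\hat f}(x+iy)=\int_\R\int_0^\infty e^{-2ixa}\big(\gamma_1\sin(2yb)O_f(a+ib)+\gamma_2e^{-2yb}O_f(a+b,a-b)\big)\d b\d a .
\end{equation}
For $0<\theta<\pi$,
\begin{multline}\label{eq:group}
\frac{O_f(re^{i\theta})}r=\int_\R r^{-2it}\Big(\gamma_3\sum_{k\geq2}h_f(D_k,t)\sin((k-1)\theta)\\
+\sum_\delta\gamma_\delta\int_\R h_f(\delta,(t+y,t-y))K_\delta(y,\theta)\d y\Big)\mathrm dt .
\end{multline}
Here $\delta=(\sgn^{k_1},\sgn^{k_2})$. The kernel $K_\delta(y,\theta)$ is $\cosh(y(\pi-2\theta))/\cosh\pi y$ if $k_1=k_2$, and $\sinh(y(\pi-2\theta))/\sinh\pi y$ otherwise.

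\smallskip\noindent\textbf{(B4)} Clozel--Delorme \cite{CD}. Let $h$ be a spectral function supported on finitely many $\delta$, such that each $h(\delta,\cdot)$ is a Paley--Wiener function of exponential type $R\geq1$. Then $h=h_f$ for some smooth $f$ supported in $G_\infty(e^{CR})$.

\end{document}
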